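\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\epsilon}
\newcommand{\p}{\partial}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\sT}{\mathsf T}
\newcommand{\Img}{\operatorname{Im}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\pv}{\operatorname{pv}}

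\begin{document}
\title[The NLS approximation for the Vlasov-Poisson system]
{The NLS approximation for the ionic Vlasov-Poisson system and its breakdown by resonant particles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We justify an envelope approximation for ion-acoustic wave packets in the one-dimensional Vlasov-Poisson system with Boltzmann electrons. It holds on the natural time scale $\eps^{-2}$, near compactly supported equilibria of fixed temperature. The limit equation depends on whether some ions travel at the group velocity. If none do, the envelope solves a cubic nonlinear Schr\"odinger (NLS) equation, for envelopes of any size and on any bounded interval of slow time. If some do, we prove for small analytic envelopes that the limit is a Schr\"odinger equation coupled to the nonlinear motion of a thin layer of resonant ions. The envelope then solves neither a cubic NLS equation nor the nonlocal equation with nonlinear Landau damping proposed by Ichikawa and Taniuti in 1973. To our knowledge, this is the first rigorous derivation of an envelope equation of Schr\"odinger type from a kinetic model.
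\end{abstract}

\maketitle
\tableofcontents

\section{\textbf{Introduction}}

In a collisionless plasma the ions are described by a distribution function $f(t,x,v)\geq0$, and the much lighter electrons may be taken in Boltzmann equilibrium with the electric potential $\phi(t,x)$. In one space dimension and in normalized units this gives the ionic Vlasov-Poisson system
\begin{equation}\label{VP}
\begin{cases}
\p_tf+v\p_xf-\p_x\phi\,\p_vf=0,\\
e^{\phi}-\p_x^2\phi=\int_\R f\,dv.
\end{cases}
\end{equation}
The Euler-Poisson system for ions results from \eqref{VP} by closing the hierarchy of moments. The closure is exact for monokinetic distributions. For a smooth distribution it is an extra modelling assumption, which discards the resonant interaction between waves and particles.

For long waves, the Korteweg-de Vries equation was derived from the Euler-Poisson system in \cite{GP,LLS}. Han-Kwan \cite{HK} derived it from \eqref{VP}, in a regime where the ion temperature tends to zero with the amplitude.

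For wave packets the expected limit is the NLS equation. It was justified by Kalyakin \cite{Ka} and by Kirrmann, Schneider and Mielke \cite{KSM}, and later for water waves \cite{TW,DSW} and for other quasilinear dispersive equations \cite{DH,He}. For the ion Euler-Poisson system, Liu and Pu \cite{LP} proved the NLS approximation, and Liu, Lu and Pu \cite{LLP} extended it to two counter-propagating packets. In these two fluid results the limit is a cubic NLS equation for every carrier wave number. All the works just quoted concern equations with finitely many branches of linear waves.

The kinetic problem differs in two ways. The linearized equation has a continuum of free-streaming modes at each wave number. More importantly, an ion moving at the group velocity stays inside the packet during the whole NLS time. Ichikawa and Taniuti \cite{IT} computed the linear response of such particles and obtained formally an NLS equation with an additional nonlocal cubic term, known as nonlinear Landau damping; see also \cite{DP}. It is also classical that trapping limits the validity of linear response \cite{ON}. We know of no theorem that identifies the envelope equation of a Vlasov system. The purpose of this paper is to identify it for \eqref{VP}.

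We consider equilibria $f_0\in C_c^\infty(\R)$ that are even and have mass one, with support $I=[-v_*,v_*]$ and $f_0'<0$ on $(0,v_*)$. The dielectric function is
\begin{equation}\label{diel}
\cD(k,\omega)=1+k^2-\cF(\omega/k),\qquad \cF(z)=\int_I\frac{f_0'(w)}{w-z}\,dw .
\end{equation}
We assume $\cF(v_*)>1$, which is true for instance when $v_*\le1$, and set $k_*=(\cF(v_*)-1)^{1/2}$. For $|k|\le k_*$ the equation $\cF(c)=1+k^2$ has one root $c(k)\ge v_*$, and $\omega(k)=kc(k)$ is the frequency of an undamped ion-acoustic wave. There are no undamped waves beyond $k_*$; compare \cite{GS,Ng}. We fix $0<k_0<k_*$ and put
\[
c_0=c(k_0),\quad \omega_0=k_0c_0,\quad c_g=\omega'(k_0),\quad
\theta=k_0x-\omega_0t,\quad X=\eps(x-c_gt),\quad T=\eps^2t .
\]
We call the packet \emph{nonresonant} if $c_g>v_*$ and \emph{resonant} if $c_g<v_*$. The first case occurs for small $k_0$ and the second for $k_0$ near $k_*$. We leave aside the borderline $c_g=v_*$.

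To write the limit equations, let
\[
r(w)=\frac1{c_0-w},\quad r_g=r(c_g),\quad m_n=\int_If_0'r^n\,dw,\quad P_n=\pv\!\int_I\frac{f_0'r^n}{w-c_g}\,dw,
\]
and define the real constants
\begin{equation}\label{coef}
\begin{gathered}
\nu=f_0'(c_g),\qquad \alpha=1-P_0,\qquad \beta=1+3k_0^2r_g^2,\\
b_0=\frac{1+m_5}{2}-\frac{(1+m_3)^2}{6k_0^2},\qquad b=b_0-P_4-r_g^2(1-P_2+\beta).
\end{gathered}
\end{equation}
The modulation system for the envelope $A(T,X)\in\mathbb C$, a slow potential $\Psi(T,X)\in\R$ and a velocity displacement $U(T,X,V)\in\R$, $V\in\R$, is
\begin{equation}\label{MS}
\begin{cases}
2k_0r_g\big(i\p_TA+\frac12\omega''(k_0)\p_X^2A\big)+(b|A|^2+\beta\Psi)A=0,\\
\p_TU+(V+U)\p_XU+\p_X\Psi=0,\\
\alpha\Psi+\nu\,\pv\!\int_\R U\,dV+\beta|A|^2=0 .
\end{cases}
\end{equation}
The principal value is taken at $V=\pm\infty$ with a smooth even cutoff. The second equation is the Vlasov equation for the ions with $v=c_g+O(\eps)$, written for the level curves of $f$. In the nonresonant case $\nu=0$ and $\alpha<0$, so that $A$ decouples:
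\begin{equation}\label{NLS}
2k_0r_g\Big(i\p_TA+\frac{\omega''(k_0)}2\p_X^2A\Big)+\Big(b-\frac{\beta^2}{\alpha}\Big)|A|^2A=0 .
\end{equation}

\begin{theorem}\label{Thm1}
Let $c_g>v_*$, $T_0>0$, $s\geq0$ and $0<\mu<\frac12$. Let $A\in C([0,T_0],H^\infty(\R))$ solve \eqref{NLS}. Then there are $C,\eps_0>0$ such that for $0<\eps<\eps_0$ the system \eqref{VP} has a smooth solution on $[0,T_0/\eps^2]$ satisfying, on this whole interval,
\begin{equation}\label{est1}
\big\|\phi-\eps(Ae^{i\theta}+c.c.)\big\|_{H^s}\le C\eps^{\frac12+\mu},\qquad
\big\|\phi-\eps(Ae^{i\theta}+c.c.)\big\|_{L^\infty}\le C\eps^{1+\mu}.
\end{equation}
\end{theorem}

In the resonant case the state includes $U$, and we generate its initial value by switching the interaction on smoothly. Fix a smooth function $\chi(T)$ that equals $0$ for $T\le-\frac12$ and $1$ for $T\ge0$. The \emph{prepared solution} with datum $A_0$ is the solution of \eqref{MS} with $|A|^2$ replaced by $\chi|A|^2$, starting from $A=A_0$, $U=0$ at $T=-1$. For $T\geq0$ it solves \eqref{MS} itself. We write $\cH$ for the Hilbert transform, with symbol $-i\sgn K$.

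\begin{theorem}\label{Thm2}
Let $c_g<v_*$ and $T_0>0$. There is $\delta_0>0$ such that the following holds whenever $0<\|e^{2|K|}\widehat A_0\|_{L^2}\le\delta_0$.
\begin{itemize}
\item[(a)] The prepared solution $(A,\Psi,U)$ exists and is smooth on $[-1,T_0]$.
\item[(b)] For $s\geq0$, $0<\mu<\frac12$ and all sufficiently small $\eps$, the system \eqref{VP} has a smooth solution on $[0,T_0/\eps^2]$ that satisfies \eqref{est1}. Its distribution function is given by $f(t,x,w+q(t,x,w))=f_0(w)$ for $w\in I$, where
\begin{equation}\label{est2}
\Big|q-\eps\big(r(w)Ae^{i\theta}+c.c.\big)-\eps U\Big(T,X,\frac{w-c_g}{\eps}\Big)\Big|\le C\eps^{1+\mu}.
\end{equation}
\item[(c)] There is no time $T\in[0,T_0]$ and there are no constants $\lambda_1,\lambda_2\in\R$ for which
\begin{equation}\label{ITeq}
i\p_TA+\frac{\omega''(k_0)}2\p_X^2A+\big(\lambda_1|A|^2+\lambda_2\cH|A|^2\big)A=0 .
\end{equation}
\end{itemize}
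\end{theorem}

Equation \eqref{ITeq} is the equation of Ichikawa and Taniuti, and for $\lambda_2=0$ it is the cubic NLS equation. Thus the validity of the NLS equation for every carrier wave, which is a theorem for the fluid model, is lost at the kinetic level. The proposed nonlocal correction does not restore it.

The proof has three parts. Firstly, we follow the level curves of $f$, which turns \eqref{VP} into a family of Burgers equations. This representation goes back to Zakharov \cite{Za}; see also \cite{Be}. Secondly, we construct approximate solutions of arbitrary order that contain the resonant layer. As in Grenier's method \cite{Gr}, any polynomial loss in the stability estimate is then harmless. Thirdly, we prove that the linearized flow grows by at most a power of $1/\eps$ over the time $T_0/\eps^2$. This is the main step. The modified energies used for fluids are replaced by a resolvent estimate for the electric potential in the space-time frequency variables. It uses smoothing estimates in the sense of Kato \cite{Kato}, and the straightening of characteristics and velocity averaging of Han-Kwan and Rousset \cite{HKR}.

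\begin{remark}
The packet has size $\eps^{1/2}$ in $H^s$ and $\eps$ in $L^\infty$, so the relative error in \eqref{est1} is $\eps^\mu$. The solutions are also stable under sufficiently small perturbations of the initial level curves; see Theorem \ref{Thm3}.
\end{remark}

\begin{remark}
Dropping the term $U\p_XU$ from \eqref{MS} gives $\Psi=-\beta(\alpha+\pi\nu\cH)^{-1}|A|^2$, and hence an equation of the form \eqref{ITeq}. For envelopes of size $\delta$ the omitted part of $\Psi$ is $O(\delta^4)$. So \eqref{ITeq} is the first term of an expansion in $\delta$, but it is not the limit as $\eps\to0$.
\end{remark}

\begin{remark}
The system \eqref{MS} is invariant under $A\mapsto\ell A(\ell^2T,\ell X)$, with the corresponding scaling of $\Psi$ and $U$. Hence Theorem \ref{Thm2} also covers every datum with $e^{\sigma|K|}\widehat A_0\in L^2$ for some $\sigma>0$, on a short interval of slow time and with a correspondingly short switch. We do not treat the resonant case after the level curves overturn. Nor do we treat colliding packets, whose beat wave is resonant with the slowest ions.
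\end{remark}

\textbf{Notations.} We write $\widehat u(K)=\int ue^{-iKX}dX$, $\langle K\rangle=(1+K^2)^{1/2}$ and $L=\log(1/\eps)$. The label $w$ and the layer variable $V$ are always related by $w=c_g+\eps V$. Constants $C,c>0$ do not depend on $\eps$.

Section 2 explains the ideas. Section 3 derives the equations for the profiles, and Section 4 solves them to all orders. Section 5 sets up the error equation and restates the theorems. Sections 6 and 7 prove the linear estimate, and Section 8 closes the argument.

\section{\textbf{The basic ideas}}

\subsection{\textbf{Constructing an approximation solution}}
Averaged over the fast phase, the packet acts on the ions through a potential of size $\eps^2$ that moves at the speed $c_g$. It displaces the level curve with label $w$ by about $\eps^2/|w-c_g|$. For $|w-c_g|\lesssim\eps$ this is comparable to the distance from resonance, so these curves move nonlinearly. They form a layer of width $\eps$, are displaced by $\eps$, and carry a density perturbation of size $\eps^2$. That is the order at which the mean flow enters the envelope equation, and this balance gives \eqref{MS}.

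We avoid matched expansions by treating the mean displacement as a symbol in $V$. The linear response of the mean flow is kept exact in $\eps$, since it cannot be expanded at very long wavelengths. Higher order corrections are obtained by repeatedly inverting the linearization of \eqref{MS}.

\subsection{\textbf{Uniform error estimates}}
Solving the linearized transport equations leads to a closed equation $(\cD-\cB)\varphi=g$ for the perturbation $\varphi$ of the potential. Here $\cD$ is the multiplier \eqref{diel} on the line $\Img\omega=\gamma$, and $\cB$ contains the effect of the packet. We show that $|\cD|^{-1/2}\cB|\cD|^{-1/2}$ has norm at most $\frac12$ when $\gamma=C_1\eps^2L$. The resulting growth $e^{\gamma t}$ costs only the factor $\eps^{-C_1T_0}$.

Near the acoustic branches $|\cD|$ can be as small as $\gamma$, while $\cB$ contains two larger terms. The carrier wave contributes $O(\eps)$, but it shifts the frequency by $\pm(k_0,\omega_0)$, and there are no nontrivial three-wave resonances. The layer contributes a term that does not vanish as $\eps\to0$. It acts mainly on waves with phase velocity near $c_g$, where $\cD$ is bounded from below.

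\section{\textbf{Formal Derivation of the Modulation System}}

\subsection{\textbf{Reformulation}}
Suppose that $q(t,x,w)$, $w\in I$, and $\phi(t,x)$ are smooth solutions of
\begin{equation}\label{CS}
\p_tq+\p_x\Big(wq+\frac{q^2}2+\phi\Big)=0,\qquad e^\phi-1-\p_x^2\phi+\int_If_0'q\,dw=0 .
\end{equation}
The function $1+\p_wq$ solves a continuity equation, so it stays positive if it is positive initially. In that case set $f(t,x,w+q)=f_0(w)$, and $f=0$ outside the band swept by these curves. Each curve is invariant under the particle flow, and $\int f\,dv=\int f_0(1+\p_wq)\,dw=1-\int f_0'q\,dw$. Thus $(f,\phi)$ is a smooth solution of \eqref{VP}.

Since $\phi$ is two derivatives smoother than $q$, the usual energy method for the Burgers equation gives local well-posedness of \eqref{CS} for small data in $C(I,H^s)$, $s\ge2$. The solution continues, and keeps any further smoothness in $(x,w)$, as long as this norm remains small.

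\begin{lemma}\label{Ldisp}
{\rm(a)} For $\Img\omega>0$ and $z=\omega/k$,
\begin{equation}\label{herg}
|\cD|\ge\frac{|\Img z|}{|z|}\Big(1+k^2+\int_I\frac{|wf_0'|}{|w-z|^2}\,dw\Big).
\end{equation}
As a function of $(k,z)$, $\cD$ extends continuously to each closed half-plane in $z$. It vanishes there only at $z=\pm c(k)$, $|k|\le k_*$.

{\rm(b)} We have $0<c_g<c_0<c(0)$, $m_1=-1-k_0^2$ and $m_2=-2k_0^2r_g$. Moreover $\beta=1-P_2-r_g^2\alpha$ and $(\alpha,\nu)\neq(0,0)$.

{\rm(c)} If $|k|,|k+k_0|\le k_*$ and $\pm\omega(k+k_0)=\pm\omega(k)+\omega_0$ for some choice of signs, then $k=0$ or $k=-k_0$.
\end{lemma}

\begin{proof}
Since $\int f_0'=0$, we have $z\cF(z)=\int wf_0'(w-z)^{-1}dw$. As $wf_0'\le0$, the imaginary part of $z\cD$ gives \eqref{herg}. For real $z$ with $0<|z|<v_*$ the boundary values of $\cF$ have imaginary part $\pm\pi f_0'(z)\ne0$, and $\cF(0)<0$. For $|z|\ge v_*$ the function $\cF(z)=\int f_0(z-w)^{-2}dw$ decreases strictly to zero in $|z|$. This proves (a).

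It follows that $c(k)$ decreases strictly in $|k|$ and that $\omega'=c-2k^2/|\cF'(c)|$. Since $f_0$ is even,
\[
c|\cF'(c)|=2\cF(c)+2\int wf_0(c-w)^{-3}dw\ge2(1+k^2),
\]
so $\omega'>0$. The values of $m_1=-\cF(c_0)$ and $m_2=\cF'(c_0)$ follow. From $r^2-r_g^2=(w-c_g)rr_g(r+r_g)$ we get $P_2-r_g^2P_0=r_gm_2+r_g^2m_1$, which is the formula for $\beta$. If $\nu=0$, then $v_*\le c_g<c(0)$ and $\alpha=1-\cF(c_g)<0$.

In (c), suppose that $k$ and $k+k_0$ are nonzero. Among the three absolute wave numbers the largest is the sum of the other two. Among the three absolute frequencies one is the sum of the other two, and it must be the largest one because $\omega$ is increasing. This contradicts the strict decrease of $c$.
\end{proof}

\subsection{\textbf{Function spaces}}
Let $J=[-1,T_0+1]$. In the resonant case set $\lambda=1/(T_0+3)$ and $\sigma(T)=1-\lambda(T+1)$. In the nonresonant case set $\lambda=\sigma=0$. Define
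\[
|u|_s=\Big\|\langle K\rangle^s\sup_{T\in J}e^{\sigma(T)|K|}|\widehat u(T,K)|\Big\|_{L^2_K}.
\]
Let $\cC$ be the Fr\'echet space with the seminorms $|\p_T^lu|_s$, $l,s\geq0$. Let $\cC_*$ be the same space with $L^1_K$ in place of $L^2_K$. Then $\cC\subset\cC_*$ and $\cC_*\cdot\cC\subset\cC$. When $\sigma=0$, $\cC=C^\infty(J,H^\infty)$.

A function $U(T,X,V)$ belongs to $\cS^m$ if $\langle V\rangle^{n-m}\p_V^nU$ is bounded in $\cC$ for every $n$, uniformly in $V\in\R$. We define $\cS^m_*$ from $\cC_*$ in the same way.

Multiplication by a fixed function $h(w)\in C_c^\infty$ is bounded on $\cS^m$, uniformly in $\eps$. Multiplication by $\eps h(w)$ is uniformly bounded from $\cS^0$ to $\cS^{-1}$. The integral $\int f_0'G\,dw$ is $O(1)$ for $G\in\cS^0$ and $O(\eps L)$ for $G\in\cS^{-1}$. We modify $r(w)$, outside a neighborhood of $I\cup\{c_g\}$, so that it belongs to $C_c^\infty$.

A family of maps between such spaces is called \emph{admissible} if it consists of real polynomials of fixed degree whose multilinear parts are continuous uniformly in $\eps$. It is $O(\eps^a)$ if it becomes admissible after division by $\eps^a$. Any finite loss of derivatives is allowed.

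\subsection{\textbf{Formal expansion}}
We look for solutions of \eqref{CS} of the form
\begin{equation}\label{ansatz}
q=\eps U+\eps\tilde q,\quad \phi=\eps^2\Phi+\eps\tilde\phi,\qquad
\tilde q=\sum_{j\ne0}q_je^{ij\theta},\quad \tilde\phi=\sum_{j\neq0}\phi_je^{ij\theta},
\end{equation}
with $\phi_1=A$, finite real sums, and $(A,\Phi,U)\in\cC\times\cC\times\cS^{-1}$. A subscript $j$ denotes the $j$th harmonic in $\theta$. For $j\ne0$ the equations are
\begin{gather}
\big(ijk_0(w-c_0)+\eps(w-c_g)\p_X+\eps^2\p_T\big)q_j
+(ijk_0+\eps\p_X)\big(\phi_j+\eps Uq_j+\tfrac\eps2(\tilde q^2)_j\big)=0,\label{Bj}\\
\big(1-(ijk_0+\eps\p_X)^2\big)\phi_j+\eps^{-1}(e^\phi-1-\phi)_j+\int_If_0'q_j\,dw=0.\label{Pj}
\end{gather}
We replace the exponential by a Taylor polynomial of high degree. Equation \eqref{Bj} has the form $q_j=r\phi_j+\eps r(\cdots)$. By the value of $m_1$, equation \eqref{Pj} then becomes $(j^2-1)k_0^2\phi_j=\eps(\cdots)$. Finitely many iterations therefore solve \eqref{Bj} for all $j\neq0$, and \eqref{Pj} for $|j|\ge2$, up to any prescribed power of $\eps$. The result is an admissible map $(A,\Phi,U)\mapsto(q_j,\phi_j)\in\cS^0\times\cC$. With $a=-(1+m_3)/(6k_0^2)$ and a smooth function $r_1(w)$,
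\begin{equation}\label{harm}
\begin{gathered}
q_1=rA+\eps(r^2UA+r_1\p_XA)+O(\eps^2),\\
\phi_2=\eps aA^2+O(\eps^2),\qquad q_2=\eps\big(ar+\tfrac12r^3\big)A^2+O(\eps^2),
\end{gathered}
\end{equation}
and the harmonics with $|j|\geq3$ are $O(\eps^2)$.

Consider \eqref{Pj} for $j=1$. The terms linear in $A$ and free of $U$ and $\Phi$ form the Taylor series of
\[
\cD\big(k_0-i\eps\p_X,\ \omega_0-i\eps c_g\p_X+i\eps^2\p_T\big)A.
\]
Here $\cD$ vanishes on the curve $\omega=\omega(k)$, and $\p_\omega\cD(k_0,\omega_0)=-m_2/k_0=2k_0r_g$. The exponential contributes $\eps^2(\Phi+(a+\frac12)|A|^2)A$. The integral contributes
\[
\eps\int f_0'r(Uq_1+q_2\bar q_1)\,dw
\]
at leading order, and every further term containing $U$ is $O(\eps^3L)$. Set $\cN_n=\int f_0'r^nU\,dV$. After division by $\eps^2$ we obtain
\begin{equation}\label{Aeq}
2k_0r_g\Big(i\p_TA+\frac{\omega''(k_0)}2\p_X^2A\Big)+(b_0|A|^2+\Phi+\cN_2)A=\eps E,
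\end{equation}
where $E=O(L)$ in $\cC$. The zeroth harmonics of \eqref{CS} are
\begin{equation}\label{mean}
\begin{gathered}
(\p_T+V\p_X)U+\p_X\big(\Phi+\tfrac12U^2+r^2|A|^2+\eps G_1\big)=0,\\
(1-\eps^2\p_X^2)\Phi+\cN_0+|A|^2+\eps H_1=0,
\end{gathered}
\end{equation}
where $G_1\in\cS^0$ and $H_1\in\cC$ are admissible functions of $(A,\Phi,U)$.

\section{\textbf{The Modified Approximation}}

\subsection{\textbf{The response of the mean flow}}
In this section all mean quantities vanish for $T\le-\frac12$. Let $m(K,\Omega)$ be holomorphic in $\Img\Omega>0$ and satisfy
\[
|m|\le\varpi(K)(\langle K\rangle+|\Omega|)^n\quad\text{for }\Img\Omega\ge1 .
\]
It defines a causal Fourier-Laplace multiplier on such functions. To estimate it, fix $K$, extend $e^{\sigma(T)|K|}\widehat u$ beyond $J$ with control of $n+2$ derivatives, and invert the Laplace transform on the line $\Img\Omega=1+\lambda|K|$. This shows that $m$ is $O(\|\varpi\|_{L^\infty})$ on $\cC$ and on $\cC_*$, and that it is $O(\|\varpi\|_{L^2})$ from $\cC$ to $\cC_*$.

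Let $\cK_V=\p_X(\p_T+V\p_X)^{-1}$, that is,
\begin{equation}\label{KV}
\widehat{\cK_VG}(T,K)=iK\int_{-1}^Te^{-iKV(T-S)}\widehat G(S,K)\,dS .
\end{equation}
Its symbol $K/(KV-\Omega)$ satisfies $|\cK_V|\le|K|$ and $|V\cK_V|\le1+|\Omega|$ for $\Img\Omega\geq1$, and $\p_V\cK_V=-\cK_V^2$. Hence
\begin{equation}\label{Kmap}
\cK_V:\cS^m\to\cS^{m-1},\qquad \cK_V:\cS^m_*\to\cS^{m-1}_* .
\end{equation}

Our unknown will be
\[
Z=(A,\Gamma,G,H)\in\mathcal Z:=\cC\times\cS^{-3/2}\times\cS^0\times\cC,
\]
where $\Gamma,G,H$ are real and vanish for $T\le-\frac12$. Given $Z$, define $(\Phi,U)$ by the linear system
\begin{equation}\label{Leps}
\begin{gathered}
U=-\cK_V\big(\Phi+\Gamma+\chi r^2|A|^2+\eps^{1/2}G\big),\\
(1-\eps^2\p_X^2)\Phi+\cN_0+\chi|A|^2+\eps^{1/2}H=0,
\end{gathered}
\end{equation}
and define $(\Psi,U^0)$ by
\begin{equation}\label{L0}
U^0=-\cK_V(\Psi+\Gamma),\qquad (\alpha+\pi\nu\cH)\Psi=-\beta\chi|A|^2+\nu\int_\R\cK_V\Gamma\,dV .
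\end{equation}

\begin{lemma}\label{Lmean}
The map $Z\mapsto(\Phi,U)\in\cC\times\cS^{-1}$ is well defined and admissible. Moreover
\begin{gather*}
U-U^0=O(\eps^{1/2}L)\ \text{ in }\cS_*^{-1/2},\\
\chi b_0|A|^2+\Phi+\cN_2=\chi b|A|^2+\beta\Psi+O(\eps^{1/2}L)\ \text{ in }\cC_* .
\end{gather*}
\end{lemma}

\begin{proof}
Put $z=c_g+\eps\Omega/K$ and $\cF_n(z)=\int f_0'r^n(w-z)^{-1}dw$. The first equation in \eqref{Leps} gives
\begin{equation}\label{Nn}
\cN_n=-\cF_n\Phi-\cF_{n+2}(\chi|A|^2)-\int f_0'r^n\cK_V(\Gamma+\eps^{1/2}G)\,dV .
\end{equation}
By \eqref{Kmap}, the last integral equals $\nu r_g^n\int\cK_V\Gamma\,dV+O(\eps^{1/2}L)$ in $\cC$.

The function $\cF_n$ is bounded and Lipschitz in each half-plane. Its boundary value at $c_g$, from the side of $z$, is the symbol of $P_n-\pi\nu r_g^n\cH$. The difference between $\cF_n(z)$ and this value is at most $C|\Omega|\min(1,\eps/|K|)$, so it is $O(\eps^{1/2})$ from $\cC$ to $\cC_*$.

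To find $\Phi$ we must invert $\cD_\eps=1+\eps^2K^2-\cF_0(z)$. Let $d>0$ be small and $\Img\Omega\ge1$.
\begin{itemize}
\item If $|z-c_g|\le d$ and $|\eps K|\le d$, then $|\cD_\eps|\geq c$, because $(\alpha,\nu)\ne(0,0)$.
\item If $|z-c_g|>d$, then \eqref{herg} gives $|\cD_\eps|^{-1}\le C|z-c_g|/|\Img z|\le C|\Omega|$.
\item Otherwise \eqref{herg} gives $|\cD_\eps|^{-1}\le C|K|/\eps\le CK^2$.
\end{itemize}
Hence $\cD_\eps^{-1}$ is uniformly bounded on $\cC$, which proves admissibility. It also follows that $\cD_\eps^{-1}-(\alpha+\pi\nu\cH)^{-1}=O(\eps^{1/2})$ from $\cC$ to $\cC_*$.

Using $\beta=1-P_2-r_g^2\alpha$, we conclude that, up to $O(\eps^{1/2}L)$ in $\cC_*$,
\[
\Phi=\Psi-r_g^2\chi|A|^2,\qquad \cN_n=-P_n\Phi-P_{n+2}\chi|A|^2+\nu r_g^n\cN,\qquad \cN:=\pi\cH\Psi-\int\cK_V\Gamma\,dV .
\]
By \eqref{L0} we have $\nu\cN=-\alpha\Psi-\beta\chi|A|^2$. Substituting this into $\cN_2$ gives the second assertion, with $b$ as in \eqref{coef}. The first follows from \eqref{Kmap}, since multiplication by $r^2-r_g^2$ is $O(\eps^{1/2})$ from $\cC$ to $\cS^{1/2}$.
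\end{proof}

The computation leading to \eqref{Nn}, with a smooth even cutoff centered at $c_g$ in place of $f_0'r^n$, shows that $\cN=\pv\int U^0dV$. Therefore a prepared solution is the same as a solution of \eqref{L0} together with $\Gamma=\frac12(U^0)^2$ and the switched first equation of \eqref{MS}.

\subsection{\textbf{The modulation system}}
Let $\mathsf S[F]$ be the solution of
\[
2k_0r_g\big(i\p_TA+\tfrac12\omega''(k_0)\p_X^2A\big)+F=0,\qquad A(-1)=A_0,
\]
given by Duhamel's formula. In the resonant case set $\iota\equiv1$. In the nonresonant case let $\iota(w)\in C_c^\infty$ equal $1$ on $I$ and $0$ near $c_g$. Define $\cP_0:\mathcal Z\to\mathcal Z$ by
\[
\cP_0(Z)=\Big(A-\mathsf S\big[(\chi b|A|^2+\beta\Psi)A\big],\ \Gamma-\tfrac12\iota(c_g)(U^0)^2,\ G,\ H\Big).
\]

\begin{proposition}\label{Pmod}
In the setting of Theorem \ref{Thm1} or of Theorem \ref{Thm2}, $\cP_0$ has a zero $Z_0$ whose first component is the envelope $A$ of that theorem, and $\cP_0'(Z_0)$ has a continuous inverse on $\mathcal Z$. In the resonant case, with $\delta=\|e^{2|K|}\widehat A_0\|_{L^2}$, each seminorm of $A$ is $O(\delta)$, and each seminorm of $\Gamma$, $\Psi$ and $U^0\in\cS^{-1}$ is $O(\delta^2)$.
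\end{proposition}

\begin{proof}
In the nonresonant case $\Psi=-\beta\chi|A|^2/\alpha$ and $\Gamma=0$. We extend the given $A$ to $J$ by solving \eqref{NLS} with the factor $\chi(T)$ in the cubic term, and set $A_0=A(-1)$. This is possible by conservation of mass and the argument of \cite{Ts}. Inverting $\cP_0'(Z_0)$ amounts to solving a linear Schr\"odinger equation with smooth coefficients.

Consider the resonant case. For functions of $(T,X,V)$, define $|\cdot|_{s,p}$ like $|\cdot|_s$, with $|\widehat u|$ replaced by its norm in $L^p_V\cap L^\infty_V$. We have $\int_{-1}^T|K|e^{(\sigma(T)-\sigma(S))|K|}dS\le1/\lambda$. For $\Psi$ independent of $V$, Plancherel's theorem in $V$ gives
\[
\int|\widehat{\cK_V\Psi}|^2dV=2\pi|K|\int_{-1}^T|\widehat\Psi(S,K)|^2dS .
\]
Thus \eqref{KV} yields, without loss of derivatives,
\begin{equation}\label{CK}
|\cK_VG|_{s,p}\le\lambda^{-1}|G|_{s,p},\qquad |\cK_V\Psi|_{s,2}\le C|\Psi|_s .
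\end{equation}
It follows that $|\Psi|_1+|U^0|_{1,2}\le C(|A|_1^2+|\Gamma|_{1,1})$. Also $|UU'|_{1,1}\le C|U|_{1,2}|U'|_{1,2}$.

Hence $\cP_0=0$ is a fixed point problem in the Banach space with norm $|A|_1+|\Gamma|_{1,1}$. The map is a constant of size $O(\delta)$ plus a polynomial without linear part. For small $\delta$ it is a contraction, and its linearization at the fixed point has norm at most $\frac12$.

We now prove smoothness, both for the fixed point and for the solutions of the linearized equation. Taking difference quotients in $X$, each $X$-derivative solves an equation with the same invertible operator, whose right-hand side involves only lower derivatives. Time derivatives of $A$ are read off from the Schr\"odinger equation. Those of $\Gamma$ are obtained from backward difference quotients in $T$. These commute with $\cK_V$, and backward shifts are bounded in our norms because $\sigma$ decreases. Induction gives bounds for all $(T,X)$-derivatives, uniformly in $V$.

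Write $U=U^0$ for the fixed point. Then $U=-\cK_V(\Psi+U^2/2)$ is $O(\langle V\rangle^{-1})$ in $\cC$. By \eqref{CK} and the same differentiation argument, $1+\cK_VU$ is invertible on $\cC$, uniformly in $V$. So $\cK_V^U=(1+\cK_VU)^{-1}\cK_V$ is $O(\langle V\rangle^{-1})$ on $\cC$. The identities
\[
\p_VU=-\cK_V^UU,\qquad \p_V\cK^U_V=-\cK_V^U(1+\p_VU)\cK_V^U
\]
show by induction that $U\in\cS^{-1}$ and that $\cK^U_V$ maps $\cS^m$ to $\cS^{m-1}$.

In the linearized equation with right-hand side $F\in\cS^{-3/2}$ in the second component, the variations satisfy $\dot\Gamma=U\dot U+F$ and $\dot U=-\cK_V^U(\dot\Psi+F)$. Hence $\dot\Gamma\in\cS^{-3/2}$. The bounds in terms of $\delta$ follow from the same induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm2} (a) and (c)]
Part (a) has just been proved. For (c) note that $\nu\ne0$, since $0<c_g<v_*$. By \eqref{L0},
\[
(\alpha+\pi\nu\cH)\Psi+\beta|A|^2=\nu\Upsilon\quad\text{for }T\ge0,\qquad \Upsilon=\frac12\int\cK_V(U^2)\,dV .
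\]
By \eqref{KV} and dominated convergence,
\begin{equation}\label{moment}
\lim_{K\to0}\frac{\widehat\Upsilon(T,K)}{K}=\frac i2\int_{-1}^T\|U(S)\|^2_{L^2_{X,V}}\,dS .
\end{equation}
For $T\ge0$ the right-hand side is nonzero. Otherwise $U$, $\Psi$ and $\chi|A|^2$ would vanish up to time $T$, whereas $\|A\|_{L^2}$ is conserved and positive.

Suppose that \eqref{ITeq} holds at time $T$. Since $A(T)$ is real analytic and nonzero, $\Psi(T)$ is a linear combination of $|A|^2$ and $\cH|A|^2$. Hence $\widehat\Upsilon=(\lambda_3+\lambda_4\sgn K)\widehat{|A|^2}$ for some constants $\lambda_3,\lambda_4$. Letting $K\to0^\pm$ gives $\lambda_3=\lambda_4=0$. Thus $\Upsilon(T)=0$, which contradicts \eqref{moment}.
\end{proof}

\subsection{\textbf{Approximations of arbitrary order}}

\begin{proposition}\label{Papp}
For all $M,s$ and $\mu<\frac12$ there is an approximation $(\bar q,\bar\phi)$ of the form \eqref{ansatz}, defined for $T\in J$, with the following properties. For $0\le t\le T_0/\eps^2$ and $w\in I$, the residuals of both equations in \eqref{CS} are at most $C\eps^M$ in $H^s$. Its profiles $(A_\eps,\Phi_\eps,U_\eps)$ are bounded in $\cC\times\cC\times\cS^{-1}$, and
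\[
A_\eps-A=O(\eps^\mu)\ \text{ in }\cC,\qquad U_\eps-U^0=O(\eps^\mu)\ \text{ in }\cS_*^{-1/2}.
\]
In the resonant case each seminorm of $U_\eps$ in $\cS^{-1}$ is at most $C\delta^2+o(1)$, with $C$ independent of $M$.
\end{proposition}

\begin{proof}
With $(\Phi,U)$ given by \eqref{Leps}, let $\cP_\eps(Z)$ have the four components
\begin{gather*}
A-\mathsf S\big[(\chi b_0|A|^2+\Phi+\cN_2)A-\eps E\big],\qquad \Gamma-\tfrac12\iota U^2,\\
G-\eps^{1/2}\chi G_1,\qquad H-\eps^{1/2}\chi H_1 .
\end{gather*}
For $T\ge0$ and $w\in I$, the equation $\cP_\eps(Z)=0$ implies \eqref{Aeq} and \eqref{mean}.

We claim that $\cP_\eps-\cP_0=O(\eps^\mu)$ on $\mathcal Z$. This follows from Lemma \ref{Lmean} and the inclusions $\cC_*\cdot\cC\subset\cC$ and $\cS_*^{-1/2}\cdot\cS^{-1}\subset\cS^{-3/2}$. We also use that multiplication by $\iota-\iota(c_g)$ is $O(\eps^{1/2})$ from $\cS^{-2}$ to $\cS^{-3/2}$.

Now set
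\[
Z_{n+1}=Z_n-\cP_0'(Z_0)^{-1}\cP_\eps(Z_n).
\]
All the maps are polynomials, so induction gives $Z_n-Z_0=O(\eps^\mu)$ and $\cP_\eps(Z_n)=O(\eps^{(n+1)\mu})$ in every seminorm. Take $n$ large, and take the order of the expansion in Section 3 large. Returning to the variable $x$ costs only a factor $\eps^{-1/2}$. The bounds on $U_\eps$ follow from Lemma \ref{Lmean} and Proposition \ref{Pmod}.
\end{proof}

\section{\textbf{Evolutionary equation for the error and restatement of the theorems}}

\subsection{\textbf{The error equation}}
We first remove the fast oscillation from the motion of the ions.

\begin{lemma}\label{Lnf}
There are a trigonometric polynomial $\zeta$ in $\theta$, with coefficients in $\cS^0$, and a profile $U^\sharp\in\cS^{-1}$ such that $Y=x+\eps\zeta$ satisfies
\[
\big(\p_t+(w+\bar q)\p_x\big)Y=w+\eps U^\sharp\big(T,\eps(Y-c_gt),V\big)+O(\eps^M)
\]
for $w\in I$, together with its $x$-derivatives. Moreover
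\[
\zeta=\zeta_1+\eps\zeta_2+O(\eps^2),\qquad \zeta_1=k_0^{-1}r^2(-iA_\eps e^{i\theta}+c.c.),
\]
where $\zeta_2$ is the sum of a term smooth in $w$ and a term in $\cS^{-1}$. Finally, $U^\sharp=U_\eps+2\eps r^3|A_\eps|^2+O(\eps)$ in $\cS^{-1}$.
\end{lemma}

\begin{proof}
After Taylor expansion of $U^\sharp(T,X+\eps^2\zeta,V)$, the equation reads
\[
k_0(w-c_0)\p_\theta\zeta+\tilde q+U_\eps-U^\sharp=-\eps\big((w-c_g)\p_X\zeta+k_0(U_\eps+\tilde q)\p_\theta\zeta\big)+O(\eps^2).
\]
Its mean determines $U^\sharp$, and its other harmonics determine $\zeta$ with zero mean. We iterate. The first two steps give the stated formulas by \eqref{harm}. Every correction has compact support in $w$, so a term $O(\eps^2)$ in $\cS^0$ is $O(\eps)$ in $\cS^{-1}$.
\end{proof}

From now on we write $A$ for $A_\eps$ and $U$ for $U^\sharp$. We multiply $A$, $U$, $\zeta$ and $\bar\phi$ by a cutoff in $T$ that equals $1$ on $[0,T_0]$ and is supported in the interior of $J$. In the nonresonant case we also multiply $U$ by $\iota(w)$. Define $\hat u$ by the exact relation
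\[
(\p_t+\hat u\p_x)Y=w+\eps U\circ Y,
\]
where $U\circ Y$ means that $x$ is replaced by $Y$. Then $\hat u=w+\bar q+O(\eps^M)$ for $T\in[0,T_0]$ and $w\in I$.

The errors $p=q-\bar q$ and $\varphi=\phi-\bar\phi$ satisfy
\begin{equation}\label{err}
\p_tp+\p_x(\hat up+\varphi)=F,\qquad (e^{\bar\phi}-\p_x^2)\varphi+\int_If_0'p\,dw=F_0,
\end{equation}
with
\begin{equation}\label{errF}
\begin{gathered}
F=-\p_x\big(\tfrac12p^2+(w+\bar q-\hat u)p\big)+O(\eps^M),\\
F_0=-e^{\bar\phi}(e^\varphi-1-\varphi)+O(\eps^M).
\end{gathered}
\end{equation}

\subsection{\textbf{Restatement of the theorems}}

\begin{theorem}\label{Thm3}
In the setting of Theorem \ref{Thm1} or of Theorem \ref{Thm2}, let $s\ge2$ and $N\geq1$ be integers. There are $M$ and $\eps_0$ such that the following holds for $\eps<\eps_0$. Every solution of \eqref{CS} with $\sup_w\|p(0)\|_{H^s}\le\eps^M$ exists on $[0,T_0/\eps^2]$ and satisfies there
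\[
\sup_{w\in I}\|p(t)\|_{H^s}+\|\varphi(t)\|_{H^{s+2}}\le\eps^N .
\]
\end{theorem}

To deduce Theorem \ref{Thm1} and Theorem \ref{Thm2} (b), take $p(0)=0$. By \eqref{harm} we have $1+\p_w\bar q=1+\p_VU_\eps+O(\eps)$. This is positive on $I$: in the resonant case because $\delta$ is small, and in the nonresonant case because $|V|\geq c/\eps$. So we obtain a solution of \eqref{VP}. The estimates \eqref{est1} and \eqref{est2} follow from \eqref{harm} and Proposition \ref{Papp}.

In Sections 6 and 7 only the first terms of the expansions matter, and these are bounded in terms of $Z_0$ up to $o(1)$. The constants there are therefore independent of $M$, provided that $\eps<\eps_0(M)$.

\section{\textbf{Velocity averages along the slow flow}}

Let $\gamma=\Lambda\eps^2$ with $1\le\Lambda\le\eps^{-1}$. We multiply all unknowns by $e^{-\gamma t}$, so that $\p_t$ becomes $\gamma+\p_t$ and frequencies satisfy $\Img\omega=\gamma$. We write $\|\cdot\|_m$ for the norm of $L^2(\R_t,H^m_x)$, $\|\cdot\|=\|\cdot\|_0$, and $\langle\cdot,\cdot\rangle$ for the space-time inner product. Set
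\[
\cG^U_w=\p_x\big(\gamma+\p_t+(w+\eps U)\p_x\big)^{-1},\qquad \cG_w=\cG^0_w .
\]
The symbol of $\cG_w$ is $(w-z)^{-1}$ with $z=\omega/k$, and
\begin{equation}\label{res}
\cG^U-\cG=-\eps\,\cG^UU\cG=-\eps\,\cG U\cG^U .
\end{equation}
The reflection $(t,x)\mapsto(-t,-x)$ turns the adjoint of $\cG^U_w$ into an operator of the same form. Every estimate below therefore also holds for the adjoint.

For a fixed smooth $h$ supported in $I$ and functions $a_w(t,x)$, $b_w(t,x)$, let
\[
\cQ[a,b]=\int h(w)\langle\cG_w^Ua_w,b_w\rangle\,dw,
\]
and let $\cQ_0$ be the same form with $U=0$. In the slow variables,
\begin{equation}\label{Qflow}
\cQ[a,b]=\int h\int_0^\infty e^{-\Lambda\tau}\big\langle\p_X[a(T-\tau,\cX)],b\big\rangle\,d\tau\,dV .
\end{equation}
Here $\cX=\cX(T-\tau)$, where $\cX(S)$ solves $\cX'=V+U(S,\cX,V)$ with $\cX(T)=X$. Put
\[
\tilde V=\frac{X-\cX}{\tau},\qquad \varrho=-\tau\frac{\p_X\cX}{\p_V\cX}.
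\]

\begin{lemma}\label{Lflow}
The functions $\p_X\cX$ and $\p_V\tilde V$ are bounded above and below by positive constants, and the $X$-derivatives of $\p_X\cX$ are bounded. For $n\le4$,
\[
\langle V\rangle^{-1}\|\p_V^n(\tilde V-V)\|_{H^4_X}+\|\p_V^n(\varrho-1)\|_{H^4_X}\le d(V)\langle\tau\rangle^C .
\]
Here $d=(C\delta^2+o(1))\langle V\rangle^{-2}$ in the resonant case, and $d=C\langle V\rangle^{-2}1_{|V|\ge c/\eps}$ in the nonresonant case.
\end{lemma}

\begin{proof}
With all integrals taken along the trajectory from $T-\tau$ to $T$,
\[
\tilde V-V=\frac1\tau\int U\,dS,\qquad \log\p_X\cX=-\int\p_XU\,dS,\qquad
\frac1\varrho=\frac1\tau\int\frac{1+\p_VU}{\p_X\cX(S)}\,dS .
\]
The profile $U$ has compact support in $T$, and $|U|+|\p_VU|\le\frac12$. This gives the first assertions, and shows that each derivative in $V$ costs at most a power of $\langle\tau\rangle$. The bound for $\tilde V-V$ follows from $U\in\cS^{-1}$.

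For $\varrho$ we use $\p_VU\in\cS^{-2}$, and we need the same decay for $\log\p_X\cX$. For $|V|\ge2$,
\[
\p_XU=\frac{d}{dS}\log\Big(1+\frac UV\Big)-\p_T\log\Big(1+\frac UV\Big)
\]
along the trajectory, and the logarithm is a symbol of order $-2$. Integration in $S$ gives the claim. The size of $d$ comes from Proposition \ref{Papp} and Lemma \ref{Lnf} in the resonant case, and from the factor $\iota$ otherwise.
\end{proof}

We set $\delta_1=\int d\,dV$. Thus $\delta_1\le C\delta^2+o(1)$ in the resonant case and $\delta_1\le C\eps$ otherwise. Lemma \ref{Lflow} also gives
\begin{equation}\label{crude}
\|\cG^U_wa\|_m\le C\gamma^{-1}\|a\|_{m+1}.
\end{equation}

\begin{lemma}\label{Lfree}
For the free flow,
\begin{gather}
|\cQ_0[a,b]|\le C\|a\|_{H^1_wL^2}\|b\|_{H^1_wL^2},\label{free1}\\
\int_I\|\cG_wa_w\|_m^2\,dw\le C\gamma^{-1}\|a\|^2_{W^{1,1}_w(L^2H^{m+1})}.\label{free2}
\end{gather}
\end{lemma}

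\begin{proof}
For $g\in H^1(\R)$ the Cauchy integral $\int g(w)(w-z)^{-1}dw$ is bounded by $C\|g\|_{H^1}$, uniformly in $z$. Apply this to $g=h\widehat a\,\overline{\widehat b}$ at each frequency to get \eqref{free1}. If $a$ does not depend on $w$, then \eqref{free2} follows from $\int|w-z|^{-2}dw=\pi|k|/\gamma$. In general, write $a_w$ as the integral of its $w$-derivative and use Minkowski's inequality.
\end{proof}

The next estimate loses a logarithm, but it needs only a norm that does not see the width of the layer:
\[
\|a\|_{\cY}=\sup_w\|a_w\|+\int_I\|\p_wa_w\|\,dw+\eps^2\sup_w\|a_w\|_1 .
\]

\begin{lemma}\label{Llog}
We have $|\cQ[a,b]|+|\cQ_0[a,b]|\le CL\|a\|_{\cY}\|b\|_{\cY}$.
\end{lemma}

\begin{proof}
Since $\p_X=\eps^{-1}\p_x$ and $dV=\eps^{-1}dw$, the range $\tau\le\eps^4$ in \eqref{Qflow} contributes at most $C\eps^2\sup_w\|a\|_1\sup_w\|b\|$. For $\tau\geq\eps^4$ use
\[
\p_X[a(\cX)]=-\frac\varrho\tau\Big(\p_V[a(\cX)]-(\p_Va)(\cX)\Big)
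\]
and integrate by parts in $V$. By Lemma \ref{Lflow}, $\int\sup_{T,X}|\p_V\varrho|\,dV\le C\langle\tau\rangle^C$. So the $V$-integral is at most $C\tau^{-1}\langle\tau\rangle^C\|a\|_\cY\|b\|_\cY$. Integrating this against $e^{-\Lambda\tau}$ gives $CL$. The case $U=0$ is included.
\end{proof}

For smoother amplitudes the logarithm can be removed.

\begin{lemma}\label{Lsharp}
If $\varphi$ and $\psi$ do not depend on $w$, then
\begin{gather}
|(\cQ-\cQ_0)[\varphi,\psi]|\le C\delta_1\|\varphi\|\,\|\psi\|,\label{sharp1}\\
|\cQ[\varphi,b]|+|\cQ[\varphi,Ub]|\le C\|\varphi\|\,\|b\|_{C^6_wL^2}.\label{sharp2}
\end{gather}
\end{lemma}

\begin{proof}
Consider an operator
\[
\varphi\mapsto\int_0^\infty\!\!\int e^{-\Lambda\tau}G(T,\tau,X,\tilde V)\,(\p_X\varphi)(T-\tau,X-\tilde V\tau)\,d\tilde V\,d\tau .
\]
Its norm on $L^2$ is at most
\begin{equation}\label{avg}
C\int_\R\sup_{T,\tau}e^{-\Lambda\tau}\|\widehat G(T,\tau,\cdot,\eta)\|_{H^1}\,d\eta,
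\end{equation}
where the Fourier transform is taken in $\tilde V$. To see this, replace the argument $X$ of $G$ by an independent variable $X_0$, and bound the value at $X_0=X$ by the $H^1_{X_0}$ norm. After Fourier transform in $X$, the kernel in $\tau$ is $iKe^{-\Lambda\tau}\widehat G(T,\tau,X_0,K\tau)$. Young's inequality and the substitution $\eta=K\tau$ give \eqref{avg}.

Change variables from $V$ to $\tilde V$ in \eqref{Qflow}. Since $\p_X\cX\,dV=\varrho\,d\tilde V$, the operator $\int h\,\cG^U_w\,dw$ has the above form with $G=h(c_g+\eps V)\varrho$. The choice $G=h(c_g+\eps\tilde V)$ gives $\int h\,\cG_w\,dw$.

On the support of $h$ we have $\eps\le C\langle V\rangle^{-1}$. By Lemma \ref{Lflow}, the difference of these two kernels and its first two $\tilde V$-derivatives therefore have $L^1_{\tilde V}H^1_X$ norms at most $C\|h\|_{C^4}\delta_1\langle\tau\rangle^C$. Its Fourier transform decays like $\langle\eta\rangle^{-2}$, and \eqref{avg} gives \eqref{sharp1}.

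In the same way, the kernel of $\int hU\cG_w^U\,dw$ equals $(hU)(T,X,\tilde V)$ up to a term that is $O(\langle\tilde V\rangle^{-2}\langle\tau\rangle^C)$ with two derivatives. The main term is a symbol of order $-1$ in $\tilde V$. By dyadic decomposition its Fourier transform is at most $C\min(|\eta|^{-1/2},\eta^{-2})$, which is integrable. Together with \eqref{free1}, this proves \eqref{sharp2} for $b$ independent of $w$, with a constant proportional to $\|h\|_{C^4}$. For general $b$, expand $b_w$ in a Fourier series in $w$ and absorb the exponentials into $h$.
\end{proof}

\section{\textbf{The linearized equation for the potential}}

Let $\sT_w\varphi=\varphi\circ Y^{-1}$, where $Y^{-1}$ is the inverse in $x$. Its adjoint is $\sT_w^*g=(\p_xY)\,g\circ Y$. By the definition of $\hat u$,
\[
\p_x(\gamma+\p_t+\hat u\p_x)^{-1}=\sT_w^*\cG^U_w\sT_w .
\]
Eliminating $p$ from \eqref{err} therefore gives $(\cD-\cB)\varphi=g$. Here $g$ is determined by $F$, $F_0$ and $p(0)$, and, with $h=f_0'$,
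\begin{equation}\label{Bform}
\langle\cB\varphi,\psi\rangle=\cQ[\sT\varphi,\sT\psi]-\cQ_0[\varphi,\psi]-\langle(e^{\bar\phi}-1)\varphi,\psi\rangle .
\end{equation}
We measure $\varphi$ in the norm $[\varphi]=\||\cD|^{1/2}\varphi\|$.

\subsection{\textbf{The singular set}}
On the line $\Img\omega=\gamma$, let $\Sigma=\{|\cD|\le\kappa\langle k\rangle^2\}$ with a small fixed $\kappa$. By Lemma \ref{Ldisp}, $k$ and $z$ are bounded on $\Sigma$, and $|z|$ exceeds any fixed number below $v_*$ if $\kappa$ is small enough. By \eqref{herg}, $|\cD|\ge c\gamma$ on $\Sigma$.

We call $\varphi$ \emph{singular} if its Fourier transform is supported in $\Sigma$, and \emph{regular} if it vanishes on $\Sigma$. Then
\begin{equation}\label{rs}
\|\varphi\|_1\le C[\varphi]\ \text{ for regular }\varphi,\qquad
\|\varphi\|_m\le C_m\gamma^{-1/2}[\varphi]\ \text{ for singular }\varphi .
\end{equation}
Moreover, at all frequencies,
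\begin{equation}\label{kato}
\int_I\frac{|f_0'|}{|w-z|^2}\,dw\le C\gamma^{-1}|\cD| .
\end{equation}
On $\Sigma$ this follows from \eqref{herg}, because $z$ stays away from $0$. Off $\Sigma$ the integral is at most $C|k|/\gamma$.

\begin{lemma}\label{Lnonres}
Let $(k,\omega)\in\Sigma$ and $(k',\omega')\in\Sigma$ satisfy
\[
k'=k+k_0+\eps K,\qquad \omega'=\omega+\omega_0+\eps c_gK+\eps^2\Omega
\]
with real $K$ and $\Omega$. Then, with $\Theta=1+K^2+|\Omega|$,
\[
|\cD(k,\omega)|\,|\cD(k',\omega')|\ge c\gamma/\Theta .
\]
\end{lemma}

\begin{proof}
Both factors are at least $c\gamma\geq c\eps^2$. So we may assume that both factors, and $\eps^2\Theta$, are smaller than a fixed small constant. By compactness and Lemma \ref{Ldisp} (c), either $k$ is near $0$ and $k'$ near $k_0$, or $k$ is near $-k_0$ and $k'$ near $0$. The two cases are symmetric, and we treat the first.

For the appropriate sign put $x_1=|\omega\mp\omega(k)|$ and $x_2=|\omega'-\omega(k')|$. Both are at least $\gamma$. Since $\cF'$ does not vanish at $c(0)$ or at $c_0$,
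\[
|\cD(k,\omega)|\ge cx_1/|k|,\qquad |\cD(k',\omega')|\ge cx_2 .
\]
Now $\omega'-\omega(k')=\omega-c_gk+O(k^2+\eps^2\Theta)$, and $c_g\ne\pm c(0)$. Hence $x_1+x_2\ge c|k|-C\eps^2\Theta$, which implies $|k|\le C\Theta(x_1+x_2)$. The product is therefore at least $cx_1x_2/(\Theta(x_1+x_2))\geq c\gamma/\Theta$.
\end{proof}

\subsection{\textbf{The main estimate}}
Write $\sT'=\sT-1$. By Lemma \ref{Lnf}, $\zeta$, $\p_w\zeta$ and their $x$-derivatives are bounded, and $\p_w\zeta_2$ is bounded in $L^1_wL^\infty$. Taylor's formula gives
\begin{equation}\label{T1}
\|\sT'\varphi\|_{H^1_wL^2}+\|\sT'\varphi\|_\cY\le C\eps\|\varphi\|_1 .
\end{equation}
For singular $\varphi$, which has bounded wave numbers, it also gives
\begin{equation}\label{T2}
\|\sT'\varphi\|_{H^1_w(L^2H^3)}\le C\eps\|\varphi\|,\qquad
\|\sT'\varphi+\eps\zeta_1\p_x\varphi\|_\cY\le C\eps^2\|\varphi\| .
\end{equation}

\begin{proposition}\label{Pmain}
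If $\delta_0$ is small in the resonant case, there is $C_1$ such that for $\Lambda=C_1L$ and small $\eps$,
\[
|\langle\cB\varphi,\psi\rangle|\le\tfrac12[\varphi][\psi].
\]
\end{proposition}

\begin{proof}
We may assume that each of $\varphi$ and $\psi$ is either regular or singular, and that $[\varphi]=[\psi]=1$. We shall prove the bound
\begin{equation}\label{goal}
C\big(\delta_1+\eps L+\Lambda^{-1/2}+L/\Lambda\big).
\end{equation}
By \eqref{rs}, it suffices to bound a term by
\begin{itemize}
\item $C\eps^2L\|\varphi\|_1\|\psi\|_1$, in all cases;
\item $C\eps\|\varphi\|_1\|\psi\|_1$, if at least one of the two functions is regular;
\item $C(\delta_1+\eps L)\|\varphi\|_1\|\psi\|_1$, if both are regular.
\end{itemize}
Split \eqref{Bform} as $\cB_1+\cB_2$, where
\begin{gather*}
\cB_1=\cQ_0[\sT\varphi,\sT\psi]-\cQ_0[\varphi,\psi]-\langle(e^{\bar\phi}-1)\varphi,\psi\rangle,\\
\cB_2=(\cQ-\cQ_0)[\sT\varphi,\sT\psi].
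\end{gather*}

\emph{Step 1: the carrier wave.} By \eqref{free1} and \eqref{T1}, $|\cB_1|\le C\eps\|\varphi\|_1\|\psi\|_1$. So let both functions be singular. By \eqref{T1}, \eqref{T2} and Lemma \ref{Llog}, up to $C\eps^2L\|\varphi\|\|\psi\|$ the form $\cB_1$ equals
\[
-\eps\Big(\cQ_0[\zeta_1\p_x\varphi,\psi]+\cQ_0[\varphi,\zeta_1\p_x\psi]+\big\langle(Ae^{i\theta}+c.c.)\varphi,\psi\big\rangle\Big).
\]
Write $A$ as a Fourier integral in $(T,X)$, with dual variables $(\Omega,K)$. Each of its modes shifts the frequency as in Lemma \ref{Lnonres}, or by the opposite amount. The accompanying multipliers are bounded on $\Sigma$, because the Cauchy integral of $f_0'r^2$ is bounded. Lemma \ref{Lnonres} therefore bounds the expression by
\[
C\eps\gamma^{-1/2}\iint|\widehat A|\,\Theta^{1/2}\,dK\,d\Omega\le C\Lambda^{-1/2}.
\]

\emph{Step 2: $\cB_2$ for two regular functions.} The term $(\cQ-\cQ_0)[\varphi,\psi]$ is bounded by \eqref{sharp1}. The three terms containing $\sT'$ are at most $C\eps L\|\varphi\|_1\|\psi\|_1$, by Lemma \ref{Llog} and \eqref{T1}.

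By passing to the adjoint, we may assume in the remaining steps that $\psi$ is singular. In the resonant case choose a smooth $\varsigma(w)$ that equals $1$ near $c_g$ and has support in $(-v_*,v_*)$. We take $\kappa$ so small that $|w-z|\ge c$ for $w$ in a neighborhood of this support and for frequencies in $\Sigma$. In the nonresonant case let $\varsigma=0$. We split $\cB_2$ according to $f_0'=(1-\varsigma)f_0'+\varsigma f_0'$.

\emph{Step 3: ions outside the layer.} On the support of $(1-\varsigma)f_0'$, the function $\eps U$ and its $x$-derivatives are $O(\eps^2)$. By \eqref{res}, this part of $\cB_2$ is at most
\[
C\eps^2\int|(1-\varsigma)f_0'|\,\|\cG^U_w\sT\varphi\|_{-2}\,\|\cG_w^*\sT\psi\|_{2}\,dw .
\]
By \eqref{res} and \eqref{crude}, and since $\eps^2/\gamma\le1$, we have $\|\cG^U_w\sT\varphi\|_{-2}\le C\|\cG_w\sT\varphi\|_{-1}$ there.

Write $\sT=1+\sT'$. Apply \eqref{kato} to the first part, and \eqref{free2} with \eqref{T1} or \eqref{T2} to the second. Since $\eps\|\varphi\|_1+\eps\|\psi\|_1\le C$ by \eqref{rs}, we find
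\[
\int|f_0'|\big(\|\cG_w\sT\varphi\|_{-1}^2+\|\cG_w^*\sT\psi\|_2^2\big)\,dw\le C\gamma^{-1}.
\]
So this part is at most $C\eps^2/\gamma=C/\Lambda$.

\emph{Step 4: ions in the layer.} Now let $h=\varsigma f_0'$ and $\cE=\cQ-\cQ_0$. Near the support of $h$, the map $w\mapsto\cG_w^*\psi$ is smooth with values in $L^2H^1$, and its derivatives are bounded by $C\|\psi\|$. Since $U\in\cS^{-1}$, it follows that $\|U\cG^*\psi\|_\cY\le C\|\psi\|$, with the norm taken over that neighborhood. By \eqref{res},
\begin{equation}\label{shift}
\cE[a,\psi]=-\eps\,\cQ[a,U\cG^*\psi].
\end{equation}
We go through the four terms of $\cE[\sT\varphi,\sT\psi]$.

The term $\cE[\sT'\varphi,\sT'\psi]$ is at most $C\eps^2L\|\varphi\|_1\|\psi\|_1$, by Lemma \ref{Llog} and \eqref{T1}. The same bound holds for $\cE[\sT'\varphi,\psi]$, by \eqref{shift}.

Consider $\cE[\varphi,\sT'\psi]$. If $\varphi$ is singular, the adjoint of the preceding estimate applies. If $\varphi$ is regular, replace $\sT'\psi$ by $-\eps\zeta_1\p_x\psi$. By \eqref{T2} and Lemma \ref{Llog} this costs $C\eps^2L\|\varphi\|_1\|\psi\|$. Since $\zeta_1$ is smooth in $w$, \eqref{sharp2} and \eqref{free1} bound the remaining term by $C\eps\|\varphi\|\|\psi\|$.

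Finally consider $\cE[\varphi,\psi]$. If $\varphi$ is regular, \eqref{shift} and \eqref{sharp2} give $C\eps\|\varphi\|\|\psi\|$. If $\varphi$ is singular, we apply \eqref{res} once more:
\[
\cE[\varphi,\psi]=-\eps\int h\,\langle\cG_w\varphi,U\cG_w^*\psi\rangle\,dw+\eps^2\cQ[U\cG\varphi,U\cG^*\psi].
\]
Since $\int_I\|U\|_{L^\infty}dw\le C\eps L$, the first term is at most $C\eps^2L\|\varphi\|\|\psi\|$. So is the second, by Lemma \ref{Llog}.

This proves \eqref{goal}. In the resonant case the constant in front of $\delta_1$ depends only on $f_0$, $k_0$ and $T_0$. We choose $\delta_0$ small, then $C_1$ large, and then $\eps$ small.
\end{proof}

\section{\textbf{The error estimates}}

We fix $\gamma=C_1\eps^2L$ and return to the unweighted unknowns.

\begin{proposition}\label{Plin}
Let $(p,\varphi)$ solve the linear system \eqref{err} on $[0,t_1]$, with given $F$ and $F_0$. Then
\[
\|e^{-\gamma t}\varphi\|_{L^2_tH^1_x}\le C\gamma^{-2}\Big(\|p(0)\|_{L^2_{x,w}}+\|e^{-\gamma t}F\|_{L^2_{t,x,w}}+\|e^{-\gamma t}F_0\|_{L^2_{t,x}}\Big).
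\]
\end{proposition}

\begin{proof}
Extend the solution by zero to $t<0$, and to $t>t_1$ by solving \eqref{err} with $F=F_0=0$. For large $t$ the coefficients are constant. Since $|\cD|\ge c\gamma\langle k\rangle^2$ for $\Img\omega\geq\gamma$, the Fourier-Laplace transform shows that $e^{-\gamma t}\varphi\in L^2(\R,H^2)$.

We have $(\cD-\cB)(e^{-\gamma t}\varphi)=g$, where $g=e^{-\gamma t}(F_0-\int f_0'p^F\,dw)$ and $p^F$ solves the transport equation in \eqref{err} with $\varphi=0$. The flow of $\hat u$ is conjugated by $Y$ to the slow flow. By Lemma \ref{Lflow}, its Jacobian is therefore bounded above and below for all times. Hence $\|g\|$ is at most $C\gamma^{-1}$ times the bracket in the statement.

Test the equation with $\psi=\cD|\cD|^{-1}(e^{-\gamma t}\varphi)$. Proposition \ref{Pmain} and \eqref{rs} give $[e^{-\gamma t}\varphi]\le C\gamma^{-1/2}\|g\|$. A second use of \eqref{rs} gives $\|e^{-\gamma t}\varphi\|_1\le C\gamma^{-1}\|g\|$.
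\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm3}]
Let $N_1=N+2s+10$ and $M\geq N_1$, and put $P(t)=\sup_w\|p(t)\|_{H^s}$. Suppose that $P\le\eps^{N_1}$ on $[0,t_1]$, where $t_1\le T_0/\eps^2$, and set
\[
\mathcal M=\sup_{0\le t\le t_1}e^{-\gamma t}P(t).
\]
The Poisson equation gives
\begin{equation}\label{ell}
\|\varphi\|_{H^{s+2}}\le C(P+\eps^M).
\end{equation}
By \eqref{errF}, the $L^2_x$ norms of $F$ and $F_0$ are at most $C(\eps^{N_1}P+\eps^M)$. Proposition \ref{Plin} yields
\begin{equation}\label{low}
\|e^{-\gamma t}\varphi\|_{L^2(0,t_1;H^1)}\le C\eps^{-5}\big(\eps^{N_1}\mathcal M+\eps^M\big).
\end{equation}

To recover the lost derivatives, write $p=\sT^*\tilde p$. The $H^s$ norms of $p$ and $\tilde p$ are equivalent, and
\[
\p_t\tilde p+\p_x\Big((w+\eps U)\tilde p+\tfrac12a_1\tilde p^2+a_2\tilde p+\sT\varphi\Big)=O(\eps^M).
\]
Here $a_1=(\sT\p_xY)^2$ is $O(1)$ and $a_2$ is $O(\eps^M)$, together with their $x$-derivatives. Every $x$-derivative of $\eps U$ of positive order is $O(\eps^2)$. The standard energy estimate for the Burgers equation therefore gives, for each $w$,
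\[
\frac{d}{dt}\|\tilde p\|_{H^s}\le C\eps^2P+C\|\varphi\|_{H^{s+1}}+C\eps^M .
\]
By interpolation and \eqref{ell},
\[
\|\varphi\|_{H^{s+1}}\le\eps^2\|\varphi\|_{H^{s+2}}+\eps^{-2s}\|\varphi\|_{H^1}\le C\eps^2(P+\eps^M)+\eps^{-2s}\|\varphi\|_{H^1}.
\]
We integrate in time, take the supremum over $w$, and multiply by $e^{-\gamma t}$. The term $C\eps^2P$ contributes $C\mathcal M/\Lambda$, which is absorbed. With \eqref{low} we obtain
\[
\mathcal M\le C\eps^{M-2}+C\eps^{-2s-1}\|e^{-\gamma t}\varphi\|_{L^2H^1}
\le C\eps^{-2s-6}\big(\eps^{N_1}\mathcal M+\eps^M\big).
\]
Thus $\mathcal M\le C\eps^{M-2s-6}$, and on $[0,t_1]$
\[
P(t)\le C\eps^{M-2s-6-C_1T_0}.
\]
The constant $C_1$ does not depend on $M$. Choosing $M>N_1+2s+7+C_1T_0$ improves the assumed bound to $P\le\frac12\eps^{N_1}$ for small $\eps$. By continuity the solution exists up to $T_0/\eps^2$ with $P\le\eps^{N_1}$, and \eqref{ell} gives the bound on $\varphi$. This proves Theorem \ref{Thm3}, and with it Theorems \ref{Thm1} and \ref{Thm2}.
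\end{proof}

\begin{thebibliography}{99}

\bibitem{Be} N. Besse, On the waterbag continuum, Arch. Ration. Mech. Anal. 199 (2011), 453--491.

\bibitem{DH} W.-P. D\"ull and M. He{\ss}, Existence of long time solutions and validity of the nonlinear Schr\"odinger approximation for a quasilinear dispersive equation, J. Differential Equations 264 (2018), 2598--2632.

\bibitem{DSW} W.-P. D\"ull, G. Schneider and C. E. Wayne, Justification of the nonlinear Schr\"odinger equation for the evolution of gravity driven 2D surface water waves in a canal of finite depth, Arch. Ration. Mech. Anal. 220 (2016), 543--602.

\bibitem{DP} K. B. Dysthe and H. L. P\'ecseli, Non-linear Langmuir wave modulation in collisionless plasmas, Plasma Phys. 19 (1977), 931--943.

\bibitem{GS} R. Glassey and J. Schaeffer, Time decay for solutions to the linearized Vlasov equation, Transport Theory Statist. Phys. 23 (1994), 411--453.

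\bibitem{Gr} E. Grenier, On the nonlinear instability of Euler and Prandtl equations, Comm. Pure Appl. Math. 53 (2000), 1067--1091.

\bibitem{GP} Y. Guo and X. Pu, KdV limit of the Euler-Poisson system, Arch. Ration. Mech. Anal. 211 (2014), 673--710.

\bibitem{HK} D. Han-Kwan, From Vlasov-Poisson to Korteweg-de Vries and Zakharov-Kuznetsov, Comm. Math. Phys. 324 (2013), 961--993.

\bibitem{HKR} D. Han-Kwan and F. Rousset, Quasineutral limit for Vlasov-Poisson with Penrose stable data, Ann. Sci. \'Ec. Norm. Sup\'er. 49 (2016), 1445--1495.

\bibitem{He} M. He{\ss}, Validity of the nonlinear Schr\"odinger approximation for quasilinear dispersive systems with more than one derivative, arXiv:2005.02051.

\bibitem{IT} Y. H. Ichikawa and T. Taniuti, Nonlinear wave modulation with account of the nonlinear Landau damping, J. Phys. Soc. Japan 34 (1973), 513--521.

\bibitem{Ka} L. A. Kalyakin, Asymptotic decay of a one-dimensional wave packet in a nonlinear dispersive medium, Math. USSR Sb. 60 (1988), 457--483.

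\bibitem{Kato} T. Kato, Wave operators and similarity for some non-selfadjoint operators, Math. Ann. 162 (1966), 258--279.

\bibitem{KSM} P. Kirrmann, G. Schneider and A. Mielke, The validity of modulation equations for extended systems with cubic nonlinearities, Proc. Roy. Soc. Edinburgh Sect. A 122 (1992), 85--91.

\bibitem{LLS} D. Lannes, F. Linares and J.-C. Saut, The Cauchy problem for the Euler-Poisson system and derivation of the Zakharov-Kuznetsov equation, in: Studies in Phase Space Analysis with Applications to PDEs, Birkh\"auser, 2013, 181--213.

\bibitem{LLP} H. Liu, Y. Lu and X. Pu, The bidirectional NLS approximation for the one-dimensional Euler-Poisson system, arXiv preprint, September 2025.

\bibitem{LP} H. Liu and X. Pu, Justification of the NLS approximation for the Euler-Poisson equation, Comm. Math. Phys. 371 (2019), 357--398.

\bibitem{Ng} T. T. Nguyen, Landau damping and the survival threshold, arXiv:2305.08672.

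\bibitem{ON} T. O'Neil, Collisionless damping of nonlinear plasma oscillations, Phys. Fluids 8 (1965), 2255--2262.

\bibitem{TW} N. Totz and S. Wu, A rigorous justification of the modulation approximation to the 2D full water wave problem, Comm. Math. Phys. 310 (2012), 817--883.

\bibitem{Ts} Y. Tsutsumi, $L^2$-solutions for nonlinear Schr\"odinger equations and nonlinear groups, Funkcial. Ekvac. 30 (1987), 115--125.

\bibitem{Za} V. E. Zakharov, Benney equations and quasiclassical approximation in the method of the inverse problem, Funct. Anal. Appl. 14 (1980), 89--98.

\end{thebibliography}
\end{document}
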